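\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\HS}{\mathfrak H}
\newcommand{\m}{\mathbf m}
\newcommand{\op}{\mathrm{op}}
\newcommand{\one}{\mathbf 1}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
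\newtheorem{assumption}{Assumption}

\begin{document}

\title[Arrhenius law for quantum Markov processes]{The sharp Arrhenius law for
metastable quantum Markov processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H=-h^2\Delta+V$ be a Schr\"odinger operator on $\T^d$ and consider a Lindblad
equation which drives the corresponding particle to the Gibbs state $e^{-\tau H/h}$.
As $h\to0$, the particle can leave a well of $V$ by thermal activation, by tunnelling,
or by a combination of the two. We assume that the coupling to the environment is
non-degenerate and that $V$ has finitely many critical points, $n_0$ of which are local
minima. We prove that the generator has exactly $n_0$ exponentially small eigenvalues,
that they are real, and that their exponential rates are the barrier heights of the
Euclidean action on the space of loops of period $\tau$. These rates are the thermal
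instanton exponents predicted in the physics literature. The result holds in every
dimension and for every $\tau$, without genericity assumption, and with or without the
Hamiltonian term which makes the process non-reversible. The proof uses a Poincar\'e
inequality for a non-commutative Dirichlet form. It also uses the fact, established here,
that the spectral function of $H$ attains Agmon's bound at every point and every
regular energy.
\end{abstract}

\maketitle

\noindent\textbf{MSC 2020:} 81S22, 81Q20, 81Q12, 35P15, 47D07.\\
\textbf{Keywords:} Lindblad equation, Metastability, Spectral theory, Semiclassical
analysis, Tunnelling, Arrhenius law.

\tableofcontents

\section{Introduction}

\subsection{Setting and motivation}

Let $d\ge1$, $\T^d=(\R/2\pi\Z)^d$, $V\in C^\infty(\T^d;\R)$ and $\tau>0$. For
$h\in(0,1]$, set
\[
H=-h^2\Delta+V,\qquad \sigma=e^{-\tau H/h}.
\]
Thus $\sigma$ is the unnormalized Gibbs state at temperature $h/\tau$. We fix a real
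orthonormal basis $(u_n)_{n\ge1}$ with $Hu_n=E_nu_n$ and identify operators with their
matrices in this basis. The derivation $D=h^{-1}[H,\cdot\,]$ multiplies the entry $Y_{nn'}$
by the Bohr frequency $\nu_{nn'}=(E_n-E_{n'})/h$. More generally, $\varphi(D)$ multiplies it
by $\varphi(\nu_{nn'})$, and we write $Y(t)=e^{itD}Y=e^{itH/h}Ye^{-itH/h}$.

We study the Lindblad equation $\partial_tA=\cL A$ for observables, where
\begin{equation}\label{eq:L}
\cL A=ia\,DA+i[G,A]+\sum_\alpha\Big(K_\alpha^*AK_\alpha-\tfrac12K_\alpha^*K_\alpha A
-\tfrac12AK_\alpha^*K_\alpha\Big)
\end{equation}
and
\[
K_\alpha=\kappa(D)f_\alpha,\qquad
G=\frac i2\tanh\Big(\frac{\tau D}4\Big)\sum_\alpha K_\alpha^*K_\alpha .
\]
The $f_\alpha$ are countably many real functions on $\T^d$, acting by multiplication,
through which the particle feels its environment. The filter $\kappa$ weights each jump
according to the energy it costs. The $f_\alpha$ and $\kappa$ do not depend on $h$.

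For $a=0$, \eqref{eq:L} is the generator with Kubo--Martin--Schwinger detailed balance of
Ding, Li and Lin \cite{DLL}, which builds on \cite{FU,CKG}. It is a quantum counterpart of
the reversible Langevin dynamics. The term $ia\,D$ is the free motion of the particle. It
preserves $\sigma$ but breaks detailed balance. After a change of time scale, $1/a$ is the
strength of the coupling to the environment.

\begin{assumption}\label{ass:filter}
The number $a=a(h)$ is real and $|a|\le e^{o(1/h)}$. The function $\kappa:\R\to(0,\infty)$
satisfies $\kappa(-\nu)=e^{\tau\nu/2}\kappa(\nu)$, and $\kappa'$ is a Schwartz function.
Moreover, $1/\kappa$ extends holomorphically to the strip $|\Im\nu|<\pi/\tau$, where
$|1/\kappa(\nu)|\le C(1+e^{\tau\Re\nu/2})$.
\end{assumption}

The main example is given by the Glauber rates $\kappa(\nu)^2=(1+e^{\tau\nu})^{-1}$. The
assumption implies $\kappa(\nu)\le C\min(1,e^{-\tau\nu/2})$ on $\R$.

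Let $\|f\|_{\mathcal W}=\sum_{k\in\Z^d}\langle k\rangle|\hat f(k)|$. The second item below
is our non-degeneracy condition on the noise.

\begin{assumption}\label{ass:coupling}
\leavevmode
\begin{enumerate}
\item[i)] $\sum_\alpha\|f_\alpha\|_{\mathcal W}^2<\infty$.
\item[ii)] There exist $N,C>0$ such that every real $f\in H^N(\T^d)$ can be written
$f=\sum_\alpha c_\alpha f_\alpha$ with $\|c\|_{\ell^2}\le C\|f\|_{H^N}$.
\end{enumerate}
\end{assumption}

For instance, a translation invariant environment is described by the family
$\gamma_k\cos(k\cdot x)$, $\gamma_k\sin(k\cdot x)$, $k\in\Z^d$. It satisfies
Assumption~\ref{ass:coupling} if $\sum\langle k\rangle^2\gamma_k^2<\infty$ and
$\gamma_k\ge c\langle k\rangle^{-N}$.

For classical diffusions at low temperature, the bottom of the spectrum is well understood.
There is one small eigenvalue per local minimum of $V$. Its exponential rate is a barrier
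height of $V$ (the Arrhenius law, see \cite{HKS}), and its prefactor is given by the
Eyring--Kramers formula \cite{BGK,HKN}. Le Peutrec and Michel \cite{LM} proved that this
description persists for non-reversible diffusions which preserve the Gibbs measure. We
refer to \cite{HHS,BLM} for kinetic equations, and to \cite{Ne} for transition times
without a Gibbs measure.

We ask the question of \cite{LM} for a quantum particle. The Arrhenius law itself must then
change, because the particle may absorb part of the energy it needs and tunnel through the
rest of the barrier. Miller \cite{Mi} and Affleck \cite{Af} predicted that the escape rate is
governed by the action of a periodic orbit of the inverted potential, the \emph{thermal
instanton}. This prediction underlies quantum rate theory \cite{HTB}, as well as the
comparison of quantum annealing with path integral Monte Carlo \cite{Is}. It is usually
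derived from equilibrium quantities, such as a thermal flux or the imaginary part of a free
energy. Our purpose is to prove it for the relaxation rates of the dynamics \eqref{eq:L}.

\subsection{Preliminary analysis}

Let $\HS$ be the Hilbert space of Hilbert--Schmidt operators on $L^2(\T^d)$. The symbol
$\|\cdot\|$ denotes the norm of $\HS$ for operators and that of $L^2$ for functions. Scalar
products are linear in the second variable. The substitution $X=\sigma^{1/4}A\sigma^{1/4}$
replaces the conjugation which turns a classical generator into a Witten Laplacian. It
leads to the quadratic form
\begin{equation}\label{eq:form}
\cE(X)=\sum_\alpha\int_\R w(t)\,\|K_\alpha(t)X-XK_\alpha(t)^*\|^2\,dt,\qquad
w(t)=\frac1{\tau\cosh(2\pi t/\tau)} .
\end{equation}
Dirichlet forms of this type go back to Park \cite{Pa}. They were used for quantum Gibbs
samplers by Chen and Rouz\'e \cite{CR}.

\begin{proposition}\label{prop:basic}
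Under Assumption~\ref{ass:filter} and item i) of Assumption~\ref{ass:coupling}, the
following hold.
\begin{enumerate}
\item[i)] One has $\cE(X)=\langle X,P_0X\rangle$, where $0\le P_0\le C$ uniformly in $h$.
The operator
\[
P=P_0-ia\,D
\]
is maximal accretive on $\HS$, and $P\sigma^{1/2}=P^*\sigma^{1/2}=0$.
\item[ii)] If $A$ has finitely many non-zero entries, then
$\sigma^{1/4}(\cL A)\sigma^{1/4}=-P(\sigma^{1/4}A\sigma^{1/4})$ entrywise. The semigroup
$e^{-tP^*}$ preserves positivity.
\item[iii)] The transposition $\mathsf TX=X^T$ satisfies $\mathsf TP_0\mathsf T=P_0$ and
$\mathsf TP\mathsf T=P^*$.
\end{enumerate}
\end{proposition}

We take $P$ as the realization of $-\cL$. With $\hat\sigma=\sigma/\tr\sigma$, a density
matrix $\rho_0=\hat\sigma^{1/4}Y_0\hat\sigma^{1/4}$ with $Y_0\in\HS$ evolves into the density
matrix $\rho_t=\hat\sigma^{1/4}(e^{-tP^*}Y_0)\hat\sigma^{1/4}$.

\subsection{The Euclidean action and the labelling of the minima}

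\begin{assumption}\label{ass:V}
The function $V$ has finitely many critical points, and $n_0\ge2$ local minima.
\end{assumption}

For a loop $\gamma\in H^1(\R/\tau\Z;\T^d)$, the Euclidean action is
\[
I(\gamma)=\int_0^\tau\Big(\tfrac14|\dot\gamma|^2+V(\gamma)\Big)dt .
\]
For $x,x'\in\T^d$, we define the communication height
\[
\cS(x,x')=\inf\ \max_{s\in[0,1]}I(\gamma_s),
\]
where the infimum runs over the continuous paths of loops $(\gamma_s)$ joining the constant
loop $x$ to the constant loop $x'$. Concatenation of paths gives
\begin{equation}\label{eq:ultra}
\cS(x,x'')\le\max\big(\cS(x,x'),\cS(x',x'')\big).
\end{equation}

\begin{definition}
Label the local minima so that $V(\m_1)\le\dots\le V(\m_{n_0})$, with ties broken
arbitrarily. Set $S_1=+\infty$ and, for $j\ge2$,
\[
\Sigma_j=\min_{i<j}\cS(\m_i,\m_j),\qquad S_j=\Sigma_j-\tau V(\m_j).
\]
Let $+\infty=S_{(1)}>S_{(2)}\ge\dots\ge S_{(n_0)}$ be the numbers $S_j$ in non-increasing
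order, and let $S_{(n_0+1)}=0$.
\end{definition}

These numbers can be computed in finite dimension. Let $d_E$ be the Agmon pseudo-distance
at energy $E$, associated with the length element $\sqrt{(V-E)_+}\,|dx|$.

\begin{lemma}\label{lem:chain}
Under Assumption~\ref{ass:V}, all the $S_j$ are positive, and
\begin{equation}\label{eq:chain}
\cS(x,x')=\inf\ \max_{1\le i\le p}\big(\tau e_i+2d_{e_i}(x_{i-1},x_i)\big).
\end{equation}
The infimum runs over finite sequences $x=x_0,\dots,x_p=x'$ and energies
$e_i\ge\max(V(x_{i-1}),V(x_i))$. If $n_0=2$, then
\begin{equation}\label{eq:double}
S_2=\inf_{E\ge V(\m_2)}\Big(\tau\big(E-V(\m_2)\big)+2d_E(\m_1,\m_2)\Big).
\end{equation}
\end{lemma}

\subsection{Main results and comments}

\begin{theorem}\label{th:main}
Suppose that Assumptions~\ref{ass:filter} to~\ref{ass:V} hold, and let
$0<\epsilon<S_{(n_0)}$. For $h$ small enough, the spectrum of $P$ in
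$\{\Re z<e^{-\epsilon/h}\}$ consists of exactly $n_0$ eigenvalues, counted with algebraic
multiplicity. They are real and semisimple. If they are ordered as
$0=\lambda_1<\lambda_2\le\dots\le\lambda_{n_0}$, then
\begin{equation}\label{eq:main}
\lim_{h\to0}h\log\lambda_k=-S_{(k)},\qquad k=2,\dots,n_0 .
\end{equation}
\end{theorem}

The limits depend only on $V$ and $\tau$. They do not depend on the filter, on the couplings,
or on the non-reversible term.

Formula \eqref{eq:double} explains the result in a double well. The particle is raised to an
energy $E$ at the Boltzmann cost, and it tunnels at that energy. Suppose that $V$ is a Morse
function and that the two wells merge at height $E_*$, through a saddle point where the
Hessian has the negative eigenvalue $-\mu$. The choice $E=E_*$ gives the classical value
$\tau(E_*-V(\m_2))$. The quadratic behaviour of $V$ at its saddle points gives
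\[
c\,\delta\le 2d_{E_*-\delta}(\m_1,\m_2)\le\big(\pi\sqrt{2/\mu}+o(1)\big)\delta
\qquad(\delta\to0^+).
\]
Hence $S_2$ equals the classical value for small $\tau$, and it is strictly smaller for
$\tau>\pi\sqrt{2/\mu}$. As $\tau\to\infty$, $S_2$ tends to $2d_{V(\m_2)}(\m_1,\m_2)$. For a
symmetric double well, this is the exponent of the square of the tunnel splitting \cite{Si}.
Theorem~\ref{th:main} thus covers the whole crossover from activation to tunnelling.

In general, the mountain pass theorem shows that $\Sigma_j$ is the action of a
$\tau$-periodic solution of $\ddot\gamma=2\nabla V(\gamma)$. This solution is either an
equilibrium or a thermal instanton. We need neither its uniqueness nor its non-degeneracy.

To our knowledge, these exponents had not been obtained before for the Lindblad dynamics of
a particle in a multi-well potential. Bottleneck theorems \cite{GKZ,RPBK} give one-sided
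bounds, which prove slow mixing of quantum Gibbs samplers. Becker, Rouz\'e and Salzmann
\cite{BRS} construct such samplers in infinite dimension and give conditions for a positive
gap, showing in particular the role of Metropolis-type filters. Becker and Zworski \cite{BZ}
treat the Lindbladian whose jump operator is the Witten differential. Its stationary state
is pure, and its rate follows the classical Eyring--Kramers law.

The main difficulty is to bound $\lambda_k$ from below. The form \eqref{eq:form} is not local,
and the $O(h^\infty)$ errors of the pseudodifferential calculus are far larger than the
quantities to be computed. Moreover, the optimal energy in \eqref{eq:double} lies in general
above the bottom of the wells, where eigenfunctions change sign and, for $d\ge2$, need not
have a WKB description. We show that an observable with small Dirichlet form acts, below any
given energy, as multiplication by a function. The gradient of this function is controlled
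by the inverse of the spectral function of $H$. The sharp lower bound on the spectral
function, Theorem~\ref{th:agmon} in the appendix, then allows us to integrate along paths, in
the spirit of \cite{HKS}. To pass from $P_0$ to $P$, we project quasimodes on the small
spectral subspace as in \cite{LM}, and we use the transposition as the PT-symmetry is used in
\cite{HHS}.

The theorem has two limitations. It gives the exponents but not the prefactors. Also,
item~ii) of Assumption~\ref{ass:coupling} excludes finite families of couplings. For such
families we obtain only the upper bound of Proposition~\ref{prop:upper}.

Although $P$ is not self-adjoint, $\lambda_2$ governs the return to equilibrium up to a
constant independent of $h$.

\begin{theorem}\label{th:return}
Under the assumptions of Theorem~\ref{th:main}, let $Q_1$ be the orthogonal projector of
$\HS$ onto $\mathbb C\sigma^{1/2}$. There is $C>0$ such that, for $h$ small enough and all
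$t\ge0$,
\[
e^{-\lambda_2t}\le\|e^{-tP}-Q_1\|_{\HS\to\HS}\le Ce^{-\lambda_2t}.
\]
Consequently, $\|\rho_t-\hat\sigma\|_{\mathrm{tr}}\le Ce^{-\lambda_2t}\|Y_0\|$ for every
density matrix $\rho_0=\hat\sigma^{1/4}Y_0\hat\sigma^{1/4}$ with $Y_0\in\HS$.
\end{theorem}

Finally, consider the Davies generator with couplings $f_\alpha$ and rates $\kappa^2$.
Generators of this type arise from Hamiltonian models in the weak coupling limit \cite{Da}.
Its dissipative part is obtained from \eqref{eq:L} by averaging over the free motion, so it
is represented on $\HS$ by the strong limit
\[
\bar P_0=\lim_{T\to\infty}\frac1T\int_0^Te^{itD}P_0e^{-itD}\,dt .
\]

\begin{corollary}\label{cor:davies}
Under the assumptions of Theorem~\ref{th:main}, the min-max values $\bar\mu_k$ of $\bar P_0$
satisfy $\liminf h\log\bar\mu_k\ge-S_{(k)}$ for $2\le k\le n_0+1$. Moreover,
$h\log\bar\mu_k\to-S_{(k)}$ for $2\le k\le n_0$ along any sequence $h\to0$ on which the
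distinct eigenvalues of $H$ below $\max V+1$ are at least $e^{-o(1/h)}$ apart.
\end{corollary}

\section{General spectral estimates}

\subsection{Proof of Proposition~\ref{prop:basic}}

For $k\in\Z^d$, let $g_k=e^{ik\cdot x}$ and $\Omega_k=-2ihk\cdot\nabla+h|k|^2$. Then
$g_k^*Hg_k=H+h\Omega_k$ and $h^{-1}[H,\Omega_k]=2ik\cdot\nabla V$. Since
$g_k^*g_k(t)=e^{it(H/h+\Omega_k)}e^{-itH/h}$, Duhamel's formula gives
\begin{equation}\label{eq:trotter}
\|g_k^*g_k(t)-e^{it\Omega_k}\|_\op\le t^2|k|\,\|\nabla V\|_\infty .
\end{equation}
Write $\kappa'(\nu)=\int b(t)e^{it\nu}dt$, with $b$ a Schwartz function. Then
\[
\kappa(D)g_k-g_k\kappa(\Omega_k)=\int b(t)\,\frac{g_k(t)-g_ke^{it\Omega_k}}{it}\,dt ,
\]
and the right-hand side has operator norm $O(|k|)$. The same argument applies to
$\kappa(-\,\cdot)$, so $\|\kappa(\pm D)f\|_\op\le C\|f\|_{\mathcal W}$. Hence $P_0$ is
uniformly bounded, and $P$ is a bounded non-negative perturbation of a skew-adjoint operator.

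We have $\sigma^sY\sigma^{-s}=e^{-s\tau D}Y$ and
$K_\alpha^*=\kappa(-D)f_\alpha=e^{\tau D/2}K_\alpha$. It follows that
$K_\alpha(t)\sigma^{1/2}=\sigma^{1/2}K_\alpha(t)^*$, which completes the proof of i).

For ii), fix $K=K_\alpha$, and let $L=e^{\tau D/4}K=e^{-\tau D/4}K^*$. Let
\[
\hat w(\nu)=\int w(t)e^{it\nu}dt=\frac1{2\cosh(\tau\nu/4)},\qquad Z=\hat w(D)(K^*K).
\]
We have $\frac12e^{\mp\tau\nu/4}(1\pm\tanh(\tau\nu/4))=\hat w(\nu)$. Therefore the
contribution of $K$ to $-\sigma^{1/4}(\cL A)\sigma^{1/4}$ is $ZX+XZ-LXL$, where
$X=\sigma^{1/4}A\sigma^{1/4}$. On the other hand, its contribution to $P_0X$ is
\[
ZX+XZ-\int w(t)\big(K(t)XK(t)+K(t)^*XK(t)^*\big)dt .
\]
In the integral, each product $L_{np}X_{pp'}L_{p'n'}$ has the coefficient
$2\cosh(\tau\nu/4)\hat w(\nu)=1$, with $\nu=\nu_{np}+\nu_{p'n'}$. The two expressions thus agree.

Now compress each $K_\alpha$ to the span of $u_1,\dots,u_n$. The relation
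$K_\alpha^*=e^{\tau D/2}K_\alpha$ persists, and \eqref{eq:L} becomes a Lindblad generator with
bounded $G$ and bounded dissipative part. Its semigroup and the adjoint semigroup preserve
positivity. As $n\to\infty$, the corresponding operators $P_0$ converge strongly, and so do
the semigroups by the Dyson series. This proves ii).

Finally, $K_\alpha$ is a real matrix, so the transpose of $K(t)X-XK(t)^*$ is
$X^TK(-t)^*-K(-t)X^T$. Hence $\cE(X^T)=\cE(X)$. Together with $\mathsf TD\mathsf T=-D$, this
gives iii). \qed

\subsection{Standard estimates for $H$}

For $E\ge\min V$, let
\[
\phi_E(y)=d_E\big(y,\{V\le E\}\big).
\]
Near a regular value $E$ of $V$, one has $\phi_E=O(\delta^{3/2})$ on $\{V\le E+\delta\}$.
Outside this set, the Agmon metrics of nearby energies have ratio close to $1$. Hence
$\phi_E(y)$ is continuous in $(E,y)$ for $E$ regular. We use the following classical facts,
for which we refer to \cite{DS,Zw}.

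\smallskip\noindent
(F1) The operator $H$ has $O(h^{-d})$ eigenvalues below any fixed energy, and the
corresponding eigenfunctions are polynomially bounded in $1/h$ in every $C^k$ norm. For each
$E$, we can therefore fix $E^h\in[E,E+O(h)]$ at distance at least $h^{d+1}$ from the spectrum
of $H$. We set $\Pi_E=\one_{(-\infty,E^h]}(H)$.

\smallskip\noindent
(F2) If $\chi\in C_c^\infty(\{V<E\})$ does not depend on $h$, then
$\Pi_E\chi=\chi+O(h^\infty)$ in every $C^k$ norm. This follows from the functional calculus,
since $\chi$ is microlocalized in $\supp\chi\times\{0\}$.

\smallskip\noindent
(F3) (Agmon estimates.) Let $E\ge\min V$. If $E_n\le E+o(1)$, then, uniformly on $\T^d$,
\[
|u_n|+|\nabla u_n|\le e^{(o(1)-\phi_E)/h}.
\]
If $\lambda$ is bounded, $\Re\lambda\le E+o(1)$, and $\lambda$ is at distance at least
$h^{d+1}$ from the spectrum, then
\[
\|e^{\phi_E/h}(H-\lambda)^{-1}e^{-\phi_E/h}\|_\op\le e^{o(1/h)} .
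\]
Both statements follow from interior regularity and the usual inequality
$\|e^{\phi_E/h}u\|\le e^{o(1/h)}(\|e^{\phi_E/h}(H-\lambda)u\|+\|u\|)$.

\subsection{Operators with small Dirichlet form}

For a smooth complex function $f$, set
\[
\delta_f(t)X=\big(\kappa(D)f\big)(t)\,X-X\,\big(\kappa(-D)f\big)(t),\qquad
\cE_f(X)=\int w(t)\|\delta_f(t)X\|^2dt .
\]
Since $\delta_f$ is linear in $f$, Assumption~\ref{ass:coupling} and the Cauchy--Schwarz
inequality give
\begin{equation}\label{eq:dom}
\cE_f(X)\le C\|f\|_{H^N}^2\,\cE(X).
\end{equation}

The filter can be changed by averaging in $t$. For $F$ holomorphic in the strip
$|\Im\nu|<\pi/\tau$, let $\|F\|_*^2=\sup_{|s|<\pi/\tau}\int|F(\nu+is)|^2d\nu$. Let $m$ be an
entire function with $\|m/\kappa\|_*<\infty$. By the Paley--Wiener theorem,
$(m/\kappa)(\nu)=\int\varphi_m(t)e^{it\nu}dt$, with
$\int|\varphi_m|^2/w\le C\|m/\kappa\|_*^2$. Therefore
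\[
\delta_{m,f}X:=\big(m(D)f\big)X-X\big(m(D)e^{\tau D/2}f\big)
=\int\varphi_m(t)\,\delta_f(t)X\,dt .
\]
For any bounded linear map $\Lambda$ from $\HS$ to a Hilbert space, it follows that
\begin{equation}\label{eq:defilter}
\|\Lambda\,\delta_{m,f}X\|^2\le C\|m/\kappa\|_*^2\int w(t)\|\Lambda\,\delta_f(t)X\|^2dt .
\end{equation}

\begin{lemma}\label{lem:conc}
Suppose that $\|X_h\|=1$ and $\cE(X_h)\to0$ along a sequence $h\to0$. Then there are
$E_*\ge\min V$ and a subsequence along which
$\liminf\|\one_J(H)X_h\one_J(H)\|>0$ for every open interval $J\ni E_*$.
\end{lemma}

\begin{proof}
We write $X=X_h$. Let $\Gamma_T(t)=(4\pi T^2)^{-1/2}e^{-t^2/4T^2}$, so that
$\int\Gamma_T(t)e^{it\nu}dt=e^{-T^2\nu^2}$.

\emph{Step 1: no mass escapes to high frequencies.} Let $k\in\Z^d$ with $|k|=1$. For
$p\in\Z^d$, let $R_p$ be the orthogonal projector of $L^2$ onto $\mathbb Cg_p$. It satisfies
$R_p\Omega_k=\omega_pR_p$, with $\omega_p=h(2k\cdot p+1)$. Fix $R,T>0$. For
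$\omega_p\le-R$, set $m_p(\nu)=e^{-T^2(\nu-\omega_p)^2}$. Then
\[
\|m_p/\kappa\|_*\le C_T,\qquad \|m_p(D)e^{\tau D/2}g_k\|_\op\le C_Te^{-\tau R/2}.
\]
The second bound holds because $m_p(\nu)e^{\tau\nu/2}$ is a Gaussian of height
$C_Te^{\tau\omega_p/2}$. Moreover,
\[
R_pg_k^*\,\big(m_p(D)g_k\big)=R_p+\int\Gamma_T(t)e^{-it\omega_p}
R_p\big(g_k^*g_k(t)-e^{it\Omega_k}\big)dt .
\]
Apply \eqref{eq:defilter} with $m=m_p$, $f=g_k$ and $\Lambda Y=R_pg_k^*Y$, and take the
$\ell^2$ norm in $p$. By \eqref{eq:dom}, \eqref{eq:trotter} and Minkowski's inequality,
\[
\|\one_{(-\infty,-R]}(\Omega_k)X\|\le C_T\cE(X)^{1/2}+CT^2+C_Te^{-\tau R/2}.
\]
The same bound holds for $X^T$. Take $T$ small and then $R$ large. This shows that the kernel
of $X$, viewed in $L^2(\T^d\times\T^d)$, is $h$-oscillating. Along a subsequence, it has a
semiclassical measure $\mu$ of mass $1$ on $T^*\T^d\times T^*\T^d$, see \cite{Zw}. We denote
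the points by $(z,z')$, after reversing the sign of the momentum in the second factor.

\emph{Step 2: the support of $\mu$.} Let $x_t(z)$ be the projection on $\T^d$ of the
Hamiltonian trajectory of $|\xi|^2+V$ starting from $z$. For $f$ real and smooth, set
\[
U_z(s)=\int\Gamma_1(t-s)f(x_t(z))\,dt .
\]
This function is entire, bounded on horizontal strips, and real on $\R$. For
$m(\nu)=e^{-\nu^2+is\nu}$ with $s\in\R$, \eqref{eq:dom} and \eqref{eq:defilter} give
\[
\delta_{m,f}X=\int\big(\Gamma_1(t-s)f(t)X-\Gamma_1(t-s+i\tau/2)Xf(t)\big)dt\longrightarrow0 .
\]
We apply Egorov's theorem for each $t$, and dominated convergence. This yields
$U_z(s)=U_{z'}(s-i\tau/2)$ for all $s\in\R$ and $(z,z')\in\supp\mu$.

Thus $U_{z'}$ is real on two horizontal lines. By the reflection principle it has period
$i\tau$, so it is bounded and hence constant. Consequently $f(x_t(z))$ and $f(x_t(z'))$ are
equal to the same constant. Since $f$ is arbitrary, $z=z'=(x,0)$ for some $x$.

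Choose such a point in $\supp\mu$ and set $E_*=V(x)$. If $\chi\in C_c^\infty(J;[0,1])$ and
$\chi(E_*)=1$, then $\|\chi(H)X\chi(H)\|$ has a positive limit by the functional calculus.
\end{proof}

\section{Geometric preparation}

We first note the following consequence of Assumption~\ref{ass:V}. For every $x$, there is a
local minimum $\m(x)$ such that
\begin{equation}\label{eq:down}
V(\m(x))\le V(x),\qquad d_e(x,\m(x))=0\quad\text{for all }e>V(x).
\end{equation}
Indeed, we can minimize $V$ on the component of $\{V<e\}$ which contains $x$, let
$e\downarrow V(x)$, and use that there are finitely many local minima. We take
$\m(\m_j)=\m_j$.

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
\emph{Step 1: the inequality $\ge$ in \eqref{eq:chain}.} Let $\gamma$ be a loop, let
$e=\min V\circ\gamma$, and let $y,y'$ be two points of $\gamma$. Since
$\frac14|\dot\gamma|^2+V-e\ge\sqrt{V-e}\,|\dot\gamma|$, we have
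\[
I(\gamma)\ge\tau e+2d_e(y,y').
\]
Given a path of loops and $\epsilon>0$, choose $0=s_0<\dots<s_p=1$ such that consecutive
loops $\gamma_{s_i}$ are uniformly $\epsilon$-close. Let $x_i$ be a point of $\gamma_{s_i}$
where $V$ is minimal. Then $x_i$ is within $\epsilon$ of a point of $\gamma_{s_{i-1}}$, and
$V(x_i)\le e_i:=V(x_{i-1})+C\epsilon$. Hence
$\tau e_i+2d_{e_i}(x_{i-1},x_i)\le I(\gamma_{s_{i-1}})+C'\epsilon$.

\emph{Step 2: the inequality $\le$.} By \eqref{eq:ultra}, it is enough to prove that
\begin{equation}\label{eq:onestep}
\cS(x,x')\le\tau E+2d_E(x,x')\qquad\text{if }V(x),V(x')\le E .
\end{equation}
Let $\Gamma:[0,\ell]\to\T^d$ be a smooth unit speed curve from $x$ to $x'$. Choose a
continuous, piecewise affine function $v$, with no constant piece, such that
$V\circ\Gamma\le v\le V\circ\Gamma+\epsilon$. Let $e$ minimize
\[
g(e)=\tau e+2\int_0^\ell\sqrt{(v-e)_+}\,ds
\]
on $[E+\epsilon,\infty)$. Minimality to the right of $e$ and Fatou's lemma give
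$\int_{\{v>e\}}(v-e)^{-1/2}ds\le\tau$.

We move along $\Gamma$, using constant loops on $\{v\le e\}$. Let $(s_-,s_+)$ be one of the
finitely many components of $\{v>e\}$, so that $v(s_\pm)=e$. For $s\in[s_-,s_+]$, consider
the loop which goes from $\Gamma(s_-)$ to $\Gamma(s)$ and back at speed $2\sqrt{v-e}$. This
takes a time at most $\tau$, and the loop rests at $\Gamma(s_-)$ for the remaining time. Let
$s$ increase to $s_+$. Then transfer the resting time continuously to $\Gamma(s_+)$, and
shrink the loop to $\Gamma(s_+)$ in the same way.

All these loops have action at most $g(e)$, and
\[
g(e)\le g(E+\epsilon)\le\tau(E+\epsilon)+2\int_\Gamma\sqrt{(V-E)_+}\,ds .
\]
This proves \eqref{eq:onestep}.

\emph{Step 3: the other statements.} Let $r$ be so small that $\m_j$ is the strict minimum of
$V$ on $\overline B(\m_j,r)$ and its only critical point there. A path of loops from $\m_j$
to another minimum contains a loop in this ball which touches its boundary. This loop either
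avoids $B(\m_j,r/2)$ or has length at least $r$. In both cases its action exceeds
$\tau V(\m_j)$ by a fixed amount. Hence $S_j>0$.

Let $n_0=2$. Every chain from $\m_1$ to $\m_2$ has a step with $\m(x_{i-1})\ne\m(x_i)$. By
\eqref{eq:down}, for this step $e_i\ge V(\m_2)$ and $d_e(x_{i-1},x_i)=d_e(\m_1,\m_2)$ for all
$e>e_i$. Together with \eqref{eq:onestep}, this gives \eqref{eq:double}.
\end{proof}

The following sets replace the critical components of the classical theory.

\begin{lemma}\label{lem:class}
For $j\ge2$, let $\cC_j=\{x:\cS(x,\m_j)<\Sigma_j\}$. Then:
\begin{enumerate}
\item[i)] $\m_j\in\cC_j$, $\m_i\notin\cC_j$ for $i<j$, and $V\ge V(\m_j)$ on $\cC_j$;
\item[ii)] if $x\in\cC_j$, $x'\notin\cC_j$ and $V(x),V(x')\le E$, then
$2d_E(x,x')\ge\Sigma_j-\tau E$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two claims follow from the definitions and from $S_j>0$. Suppose that $x\in\cC_j$
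and $V(x)<V(\m_j)$. By \eqref{eq:down} and \eqref{eq:onestep}, $\cS(x,\m(x))\le\tau V(x)$.
Then $\m(x)\in\cC_j$, although it is some $\m_i$ with $i<j$. This proves i). Item ii) follows
from \eqref{eq:ultra} and \eqref{eq:onestep}.
\end{proof}

\section{Spectral analysis of the small eigenvalues}

In this section, $\theta>0$ is a small parameter, fixed independently of $h$. We write
$p\preceq q$, or $p=\tO(q)$, if $|p|\le e^{C\theta/h}q$ for $h$ small enough, where $C$
depends only on $\tau$. Constants and powers of $h$ are absorbed by this notation, even when
they depend on $\theta$. In particular, by (F1), it does not distinguish between entrywise,
operator and Hilbert--Schmidt bounds at bounded energy.

\subsection{Construction of the quasimodes}

Let $e_l=e_0+l\theta$, where $e_0\in(\min V-\theta,\min V)$ is chosen so that no $e_l$ is a
critical value. Let $\Pi^l=\Pi_{e_l}-\Pi_{e_{l-1}}$ for $l\ge1$. We say that $n$ lies in the
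window $l$ if $u_n\in\Ran\Pi^l$.

Fix $j\ge2$, and consider the indices $l\ge1$ such that $\tau e_l<\Sigma_j$. Set
\[
\varphi_l^+=d_{e_l}\big(\cdot,\{V\le e_l\}\cap\cC_j\big),\qquad
\varphi_l^-=d_{e_l}\big(\cdot,\{V\le e_l\}\setminus\cC_j\big),
\]
the distance to the empty set being $+\infty$. These functions are non-increasing in $l$, and
$\phi_{e_l}=\min(\varphi_l^+,\varphi_l^-)$. Lemma~\ref{lem:class} gives
\[
\varphi_l^++\varphi_l^-\ge b_l:=\tfrac12(\Sigma_j-\tau e_l).
\]
The interiors of the two sets $Z_l^\pm=\{\varphi_l^\pm\le\varphi_l^\mp+\theta\}$ cover $\T^d$.
Choose $\chi_l\in C^\infty(\T^d;[0,1])$ with $\supp\chi_l\subset Z_l^+$ and
$\supp(1-\chi_l)\subset Z_l^-$. Thus, at each energy, the cutoff is placed halfway through the
barrier seen at that energy.

\begin{definition}
Set $A_1=\mathrm{Id}$ and $\cC_1=\T^d$. For $j\ge2$, set
$A_j=\sum_{\tau e_l<\Sigma_j}\Pi^l\chi_l\Pi^l$. The quasimodes are the real symmetric matrices
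\[
X_j=e^{\tau V(\m_j)/2h}\,\sigma^{1/4}A_j\sigma^{1/4},\qquad 1\le j\le n_0 .
\]
\end{definition}

For $l'\le l$, we have
\begin{equation}\label{eq:cut}
\phi_{e_l}+\phi_{e_{l'}}\ge b_l-2\theta\quad\text{on }
\supp\nabla\chi_{l'}\cup\supp(\chi_l-\chi_{l'}).
\end{equation}
Indeed, each point of this set belongs to $Z_l^\pm\cap Z_{l'}^\mp$ for one choice of sign.
There, $\phi_{e_l}\ge\varphi_l^\pm-\theta$ and
$\phi_{e_{l'}}\ge\varphi_{l'}^\mp-\theta\ge\varphi_l^\mp-\theta$.

\subsection{Quasimodal estimates}

\begin{proposition}\label{prop:upper}
For $2\le k\le n_0$, let $F_k$ be the span of $k$ quasimodes with the largest values of $S_j$.
If $\theta$ and then $h$ are small enough, then $\dim F_k=k$ and
\[
\cE(X)+\|DX\|^2\preceq e^{-S_{(k)}/h}\|X\|^2\qquad\text{for all }X\in F_k .
\]
This does not require item ii) of Assumption~\ref{ass:coupling}.
\end{proposition}

\begin{proof}
In the first three steps, fix $j\ge2$ and write $A=A_j$ and $X=\sigma^{1/4}A\sigma^{1/4}$.

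\emph{Step 1: the commutator with $H$.} If $n,n'$ lie in the window $l$, then (F3) and
\eqref{eq:cut} give
\[
[H,A]_{nn'}=\langle u_n,[H,\chi_l]u_{n'}\rangle=\tO(e^{-b_l/h}).
\]
The other entries vanish. Since $\tau e_l/2+b_l=\Sigma_j/2$, we obtain
$\|DX\|\preceq e^{-\Sigma_j/2h}$.

\emph{Step 2: the commutator with a real function $f$.} Let $n,n'$ lie in the windows $l,l'$,
with $l'\le l$ and $\tau e_l<\Sigma_j$. We represent $\Pi^l$ by an integral of the resolvent
over a rectangle which crosses the real axis at $e_{l-1}^h$ and $e_l^h$. This gives
\[
Au_n=\chi_lu_n+r_n,\qquad
r_n=\frac1{2\pi i}\oint(H-\lambda)^{-1}[H,\chi_l]u_n\,\frac{d\lambda}{E_n-\lambda},
\]
and a similar formula for $u_{n'}$. Therefore
\[
[f,A]_{nn'}=\langle u_n,f(\chi_{l'}-\chi_l)u_{n'}\rangle
+\langle fu_n,r_{n'}\rangle-\langle r_n,fu_{n'}\rangle .
\]
In the last two terms, move the resolvent to the other side of the scalar product. By (F3),
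for $\lambda$ on either contour, $(H-\lambda)^{-1}fu_n$ and $(H-\lambda)^{-1}fu_{n'}$ are
$\tO(\|f\|_\infty)$ in $L^2$ after multiplication by $e^{\phi_{e_l}/h}$. We then use
\eqref{eq:cut} with the pair $(l,l')$ for the first two terms, and with $(l,l)$ for the third.
We get $[f,A]_{nn'}=\tO(\|f\|_\infty e^{-b_l/h})$.

For the remaining entries, $\max(E_n,E_{n'})\ge\Sigma_j/\tau-\theta$, and we use
$\|[f,A]\|\preceq\|f\|_\infty$. Altogether,
\begin{equation}\label{eq:comm}
\sum_{n,n'}e^{-\tau\max(E_n,E_{n'})/h}\,|[f,A]_{nn'}|^2
\preceq\|f\|_\infty^2e^{-\Sigma_j/h}.
\end{equation}

\emph{Step 3: the Dirichlet form.} Let $f=f_\alpha$ and $K=K_\alpha$. The $(n,n')$ entry of
$K(t)X-XK(t)^*$ is
\[
\sum_pe^{it\nu_{np}}\kappa(\nu_{np})f_{np}X_{pn'}
-\sum_pX_{np}f_{pn'}e^{it\nu_{pn'}}\kappa(-\nu_{pn'}).
\]
In the first sum, replace $\nu_{np}=\nu_{nn'}-\nu_{pn'}$ by $\nu_{nn'}$, and replace $X_{pn'}$
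by $e^{\tau\nu_{pn'}/4}X_{pn'}=e^{-\tau E_{n'}/2h}A_{pn'}$. The functions $\kappa$ and
$\kappa'$ are bounded, and $|\nu_{pn'}|\le2\theta/h$ when $X_{pn'}\ne0$. Hence each term changes
by $\tO((1+|t|)|f_{np}||(DX)_{pn'}|)$.

Treat the second sum in the same way, and use
$\kappa(-\nu_{nn'})e^{-\tau E_n/2h}=\kappa(\nu_{nn'})e^{-\tau E_{n'}/2h}$. The entry becomes
\[
e^{it\nu_{nn'}}\kappa(\nu_{nn'})e^{-\tau E_{n'}/2h}[f,A]_{nn'} .
\]
The matrix $DX$ has polynomially many non-zero entries, and the rows and columns of $f$ have
$\ell^2$ norm at most $\|f\|_\infty$. So the total error is
$\tO((1+|t|)\|f\|_\infty\|DX\|)$ in $\HS$. Finally,
$\kappa(\nu_{nn'})e^{-\tau E_{n'}/2h}\le Ce^{-\tau\max(E_n,E_{n'})/2h}$. Using \eqref{eq:comm}
and Step~1, and summing over $\alpha$, we obtain
\begin{equation}\label{eq:qm}
\cE(X_j)+\|DX_j\|^2\preceq e^{-S_j/h}.
\end{equation}
For $j=1$, the left-hand side vanishes.

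\emph{Step 4: linear independence.} Let $l(i)$ be the index such that
$e_{l(i)-1}<V(\m_i)<e_{l(i)}$. Let $\zeta_i$ be a real, smooth, $L^2$-normalized function
supported in a small neighborhood of $\m_i$. By (F2) and (F3),
$v_i:=\Pi^{l(i)}\zeta_i=\zeta_i+O(h^\infty)$. The linear forms
\[
\ell_i(Y)=e^{-\tau V(\m_i)/2h}\langle\sigma^{-1/4}v_i,Y\sigma^{-1/4}v_i\rangle
\]
satisfy $\ell_i(Y)=\tO(\|Y\|)$ and
\[
\ell_i(X_j)=e^{\tau(V(\m_j)-V(\m_i))/2h}\langle v_i,A_jv_i\rangle .
\]
If $V(\m_i)>V(\m_j)$, this is $o(1)$. If $V(\m_i)<V(\m_j)$, it vanishes for small $\theta$,
because $\chi_{l(i)}=0$ by Lemma~\ref{lem:class}. If $V(\m_i)=V(\m_j)$, it equals
$\one_{\cC_j}(\m_i)+o(1)$. Indeed, for $j\ge2$ and small $\theta$ we have $b_{l(i)}>\theta$,
so $\chi_{l(i)}$ is equal to $\one_{\cC_j}(\m_i)$ near $\m_i$.

Thus $(\ell_i(X_j))_{i,j}$ converges to a triangular matrix with unit diagonal. It follows
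that $|c|\preceq\|\sum_jc_jX_j\|$ for all $c\in\mathbb C^{n_0}$. With \eqref{eq:qm}, this
proves the proposition.
\end{proof}

\subsection{A Poincar\'e inequality}

Let $\mu_1\le\mu_2\le\cdots$ be the min-max values of $P_0$.

\begin{proposition}\label{prop:lower}
For $2\le k\le n_0+1$, one has $\liminf_{h\to0}h\log\mu_k\ge-S_{(k)}$.
\end{proposition}

The estimates of this subsection are uniform in $X\in\HS$. Let $M=S_{(2)}+1$ and set
\[
\cN=\cE(X)^{1/2}+e^{-M/h}\|X\|,\qquad \eta_E=e^{\tau E/2h}\cN .
\]
We keep only the part of the observable $\sigma^{-1/4}X\sigma^{-1/4}$ which changes the energy
by about $\theta$ at most. More precisely, we define
\[
\psi(\nu)=\int_{|s|\le\theta/h}e^{-(\nu-s)^2}ds,\qquad
B=\psi(D)\big(\sigma^{-1/4}X\sigma^{-1/4}\big),\qquad B'=DB .
\]
Let $E>\min V$, $v\in\Ran\Pi_E$ and $s\ge0$. The Gaussian decay of $\psi$ outside
$[-\theta/h,\theta/h]$ gives
\begin{equation}\label{eq:apriori}
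\|Bv\|_{H^s}\preceq e^{\tau E/2h}\|X\|\|v\|,\qquad
\|(1-\Pi_{E+2\theta})Bv\|_{H^s}\preceq\eta_E\|v\| .
\end{equation}
In fact, the second norm is $O(e^{-c/h^2}\|X\|\|v\|)$. The same bounds hold for $B'$.
Replacing $X$ by $X^T$ leaves $\cN$ unchanged and turns $B,B'$ into $B^T,-B'^T$. Hence all the
estimates also hold for the transposed matrices.

\begin{lemma}\label{lem:wronski}
For $E>\min V$ and $u,v\in\Ran\Pi_E$, the pointwise products satisfy
\[
\|u\,Bv-v\,B^Tu\|_{C^3}\preceq\eta_E\|u\|\|v\| .
\]
The same holds with $B'$ in place of $B$.
\end{lemma}

\begin{proof}
By (F1), we may take $u=u_n$ and $v=u_{n'}$. Let $W=u_nBu_{n'}-u_{n'}B^Tu_n$, so that
$\int fW=[f,B]_{nn'}$ for smooth $f$. Let $\omega=\nu_{nn'}$ and
$m(\nu)=e^{-\tau\nu/4}\psi(\omega-\nu)$. Since $\omega-\nu_{np}=\nu_{pn'}$ and
$\omega-\nu_{pn'}=\nu_{np}$, we have the exact identity
\[
(\delta_{m,f}X)_{nn'}=e^{-\tau(E_n+E_{n'})/4h}\,[f,B]_{nn'} .
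\]
By Assumption~\ref{ass:filter}, $|m/\kappa|\le Ce^{\tau|\Re\nu|/4}|\psi(\omega-\nu)|$ in the
strip. Thus $\|m/\kappa\|_*\preceq e^{\tau|\omega|/4}$. Now \eqref{eq:defilter} and
\eqref{eq:dom} give
\[
|[f,B]_{nn'}|\preceq e^{\tau\max(E_n,E_{n'})/2h}\|f\|_{H^N}\cE(X)^{1/2}.
\]
Hence $\|W\|_{H^{-N}}\preceq e^{\tau E/2h}\cE(X)^{1/2}\le\eta_E$.

On the other hand, \eqref{eq:apriori} gives $\|W\|_{H^s}\preceq e^{M/h}\eta_E$ for every $s$.
For $s$ large enough, we have $\|W\|_{C^3}\le C\|W\|_{H^{-N}}^{1-\vartheta}\|W\|_{H^s}^\vartheta$
with $M\vartheta\le\theta$. This proves the claim for $B$. For $B'$, replace $\psi(\nu)$ by
$\nu\psi(\nu)$.
\end{proof}

In the classically allowed region, Lemma~\ref{lem:wronski} says that both $B$ and $[H,B]$ act
as multiplication operators. This forces the second one to be small.

\begin{lemma}\label{lem:rigid}
For $E>\min V$, one has $\|B'\Pi_E\|\preceq\eta_E$ and $\|[\Pi_E,B]\|\preceq\eta_E$.
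\end{lemma}

\begin{proof}
Let $E'=E+4\theta$, and let $y$ belong to the compact set $\mathcal K=\{V\le E+3\theta\}$. By
(F2), there are $v_0,\dots,v_d\in\Ran\Pi_{E'}$, bounded in $L^2$, such that
\[
v_0=1+O(h^\infty),\qquad v_i=x_i-y_i+O(h^\infty)\quad(1\le i\le d)
\]
in $C^3(U)$, where $U$ is a fixed neighborhood of $y$. On $U$, define $c=B^Tv_0/v_0$ and
$c'=B'^Tv_0/v_0$. By Lemma~\ref{lem:wronski}, for $v\in\Ran\Pi_{E'}$ we have in $C^3(U)$
\[
Bv=cv+\tO(\eta_E\|v\|),\qquad B'v=c'v+\tO(\eta_E\|v\|).
\]
Insert these relations, for $v$ and for $Hv$, into $hB'v=HBv-BHv$. We get, in $C^1(U)$,
\[
(c'+h\Delta c)\,v+2h\nabla c\cdot\nabla v=\tO(\eta_E\|v\|).
\]
Take $v=v_0,\dots,v_d$. The matrix with rows $(v_i,\nabla v_i)$ has an inverse bounded in
$C^1(U)$. Hence $\nabla c$ and $c'+h\Delta c$ are $\tO(\eta_E)$ in $C^1(U)$, and so
$c'=\tO(\eta_E)$ uniformly on $U$. Covering $\mathcal K$ by finitely many such neighborhoods,
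we obtain $\|\one_{\mathcal K}B'v\|\preceq\eta_E\|v\|$.

Now let $v\in\Ran\Pi_E$. By (F3), $\|\one_{\mathcal K^c}\Pi_{E+2\theta}\|_\op\le\frac12$.
Therefore
\[
\|B'v\|\le\|\one_{\mathcal K}B'v\|+\tfrac12\|B'v\|+\|(1-\Pi_{E+2\theta})B'v\| ,
\]
and the first estimate follows from \eqref{eq:apriori}.

If $E_{n'}\le E^h<E_n$, then $|B_{nn'}|\le h^{-d}|B'_{nn'}|$ by the choice of $E^h$. This
bounds $(1-\Pi_E)B\Pi_E$. The bound on $\Pi_EB(1-\Pi_E)$ follows by transposition.
\end{proof}

We now enter the forbidden region. Let $E>\min V$ be a regular value. Set
\[
B_E=\Pi_EB\Pi_E,\qquad \pi_y=\sum_{E_n\le E^h}u_n(y)u_n,\qquad \hat\pi_y=\pi_y/\|\pi_y\| .
\]
Then $\langle\pi_y,v\rangle=v(y)$ for $v\in\Ran\Pi_E$. Theorem~\ref{th:agmon} and (F3) give,
uniformly in $y$,
\begin{equation}\label{eq:pi}
\|\pi_y\|=e^{(o(1)-\phi_E(y))/h},\qquad \|\nabla_y\hat\pi_y\|\le e^{o(1/h)} .
\end{equation}
Define the smooth function $c_E(y)=\langle\hat\pi_y,B_E\hat\pi_y\rangle$. For each $y$, it is
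a continuous linear form in $X$.

\begin{lemma}\label{lem:c}
Let $E>\min V$ be a regular value.
\begin{enumerate}
\item[i)] Uniformly in $y\in\T^d$,
\[
\|(B_E-c_E(y))\hat\pi_y\|+|\nabla c_E(y)|\preceq e^{2\phi_E(y)/h}\eta_E .
\]
\item[ii)] If $E'$ is a regular value and $V(y)<E'<E$, then $|c_E(y)-c_{E'}(y)|\preceq\eta_E$.
\item[iii)] $\|B_E\|\preceq\eta_E+\sum_{V(\m_j)<E}|c_E(\m_j)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v\in\Ran\Pi_E$. By Lemma~\ref{lem:rigid}, (F1) and \eqref{eq:apriori}, we have
$\|(1-\Pi_E)Bv\|_{L^\infty}\preceq\eta_E\|v\|$, and the same holds for $B^T$.
Lemma~\ref{lem:wronski} then gives, for $u,v\in\Ran\Pi_E$,
\[
|u(y)(B_Ev)(y)-v(y)(B_E^Tu)(y)|\preceq\eta_E\|u\|\|v\| .
\]
This means that the commutator of $B_E$ with the rank one operator
$\pi_y\langle\pi_y,\cdot\rangle$ is $\tO(\eta_E)$. Applying this commutator and its adjoint to
$\hat\pi_y$, we find
\[
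\|(B_E-c_E(y))\hat\pi_y\|+\|(B_E-c_E(y))^*\hat\pi_y\|\preceq\eta_E\|\pi_y\|^{-2}.
\]
Since $\hat\pi_y$ is a real unit vector, it is orthogonal to its derivatives. Therefore
\[
\nabla c_E=\langle\nabla\hat\pi_y,(B_E-c_E)\hat\pi_y\rangle
+\langle(B_E-c_E)^*\hat\pi_y,\nabla\hat\pi_y\rangle ,
\]
and i) follows from \eqref{eq:pi}.

For ii), let $\pi_y'=\Pi_{E'}\pi_y$, which is the vector associated with $E'$. Both vectors
have norm $e^{o(1/h)}$. By i),
$\langle\pi_y',B\pi_y\rangle=c_E(y)\|\pi_y'\|^2+\tO(\eta_E)$. By Lemma~\ref{lem:rigid} at the
energy $E'$, the same number equals $c_{E'}(y)\|\pi_y'\|^2+\tO(\eta_{E'})$. This proves ii).

For iii), let $\mathcal K=\{\phi_E\le\theta\}$. We have $\|B_E\|^2=\int\|B_E\pi_y\|^2dy$. The
integral over $\mathcal K^c$ is $\|B_E\one_{\mathcal K^c}\|^2$, which is at most
$\frac12\|B_E\|^2$ by (F3). Hence i) gives $\|B_E\|\preceq\eta_E+\sup_{\mathcal K}|c_E|$.

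Each component of the open set $U=\{\phi_E<2\theta\}$ contains a component of $\{V\le E\}$, and
therefore some $\m_j$ with $V(\m_j)<E$. By compactness, every point of $\mathcal K$ is joined to
such a minimum by a path in $U$ of uniformly bounded length. Since $\nabla c_E=\tO(\eta_E)$ on
$U$, this proves iii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $E$ be a regular value and $V(x),V(x')<E$. Choose a path from $x$ to $x'$ of Agmon length
at most $d_E(x,x')+\theta$. Both endpoints are in $\{V\le E\}$, so
$2\phi_E\le d_E(x,x')+\theta$ on the path. Item i) of Lemma~\ref{lem:c} gives
\begin{equation}\label{eq:jump}
|c_E(x)-c_E(x')|\preceq e^{(\tau E+2d_E(x,x'))/2h}\,\cN .
\end{equation}

Let $c_j$ be the value $c_E(\m_j)$ at some fixed regular $E\in(V(\m_j),V(\m_j)+\theta)$. Take a
chain from $\m_i$ to $\m_j$ which is optimal in \eqref{eq:chain} up to $\theta$. After a small
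increase, its energies are regular and satisfy $e_p>\max(V(x_{p-1}),V(x_p))$ for each $p$. Use
\eqref{eq:jump} along each step, and item ii) of Lemma~\ref{lem:c} to change energy at each
point. This yields
\[
|c_i-c_j|\preceq e^{\cS(\m_i,\m_j)/2h}\,\cN .
\]

Let $\mathcal V$ be the set of $X$ such that $c_j=0$ for $k-1$ indices $j$ with the largest
values of $S_j$. These include $j=1$. The subspace $\mathcal V$ is closed and has codimension
at most $k-1$. For every other index $j$, we have $S_j\le S_{(k)}$, and there is $i<j$ with
$\cS(\m_i,\m_j)=\tau V(\m_j)+S_j$. Since $V(\m_i)\le V(\m_j)$, induction on $j$ shows that
$|c_j|\preceq e^{(\tau V(\m_j)+S_{(k)})/2h}\cN$ for all $j$ and all $X\in\mathcal V$. Items ii)
and iii) of Lemma~\ref{lem:c} then give, for every regular value $E>\min V$,
\begin{equation}\label{eq:poincare}
\|B_E\|\preceq e^{(\tau E+S_{(k)})/2h}\,\cN,\qquad X\in\mathcal V .
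\end{equation}

Suppose that $\mu_k<e^{-(S_{(k)}+\epsilon)/h}$ along a sequence $h\to0$, with $0<\epsilon<1$.
By the min-max principle, there are $X_h\in\mathcal V$ with $\|X_h\|=1$ and
$\cN\le2e^{-(S_{(k)}+\epsilon)/2h}$. Let $E_*$ be given by Lemma~\ref{lem:conc}. Take
$J=(E_*-\theta/2,E_*+\theta/2)$ and a regular value $E\in(E_*+\theta/2,E_*+\theta)$. Since
$\psi\ge\frac12$ on $[-\theta/h,\theta/h]$, along a subsequence we have
\[
\|B_E\|\ge\tfrac12e^{\tau(E_*-\theta/2)/2h}\|\one_J(H)X_h\one_J(H)\|
\ge c\,e^{\tau(E-2\theta)/2h}.
\]
With \eqref{eq:poincare}, this gives $1\preceq e^{-\epsilon/2h}$. That is impossible if $\theta$
was chosen small compared with $\epsilon$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

It is enough to treat $\epsilon<S_{(n_0)}/10$, because the statement for larger $\epsilon$ then
follows from \eqref{eq:main}. Let $g=4e^{-\epsilon/h}$. Recall that $\|P_0X\|^2\le C\cE(X)$ and
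$|a|\le e^{o(1/h)}$. For $\theta$ small enough, Proposition~\ref{prop:upper} gives, for
$X\in F_k$,
\begin{equation}\label{eq:Fk}
\cE(X)\le e^{(\epsilon-S_{(k)})/h}\|X\|^2,\qquad
\|PX\|+\|P^*X\|\le e^{(\epsilon-S_{(k)}/2)/h}\|X\| .
\end{equation}

\emph{Step 1: the number of eigenvalues.} Let $Q_F$ be the orthogonal projector onto
$F=F_{n_0}$, and let $Q^0=\one_{[0,g)}(P_0)$. By Proposition~\ref{prop:lower} and \eqref{eq:Fk},
$Q^0$ has rank $n_0$. The inequality $g\|(1-Q^0)X\|^2\le\cE(X)$, applied on $F$, shows that
$Q^0=Q_F+o(1)$. The same inequality then gives
\begin{equation}\label{eq:coercive}
\cE(Y)\ge\tfrac g2\|Y\|^2\qquad\text{if }\|Q_FY\|\le\tfrac12\|Y\| .
\end{equation}

Let $\widetilde P=(1-Q_F)P(1-Q_F)$. By \eqref{eq:Fk}, $P-\widetilde P=O(e^{-4\epsilon/h})$. The
operator $\widetilde P$ is a bounded perturbation of a skew-adjoint operator. It vanishes on
$F$, and its real part on $F^\perp$ is at least $g/2$. Hence
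\[
\|(\widetilde P-z)^{-1}\|\le\max(|z|^{-1},4/g)\qquad\text{for }\Re z\le g/4,\ z\ne0 .
\]
By a Neumann series, the spectrum of $P$ in $\{\Re z\le g/4\}$ lies in $\{|z|<g/8\}$, and
$(P-z)^{-1}=O(1/g)$ on the circle $|z|=g/8$. The Riesz projector $Q$ of $P$ for this circle
satisfies $Q=Q_F+o(1)$. In particular, it has rank $n_0$.

\emph{Step 2: reality.} By Proposition~\ref{prop:basic}, $P$ and $Q$ are symmetric for the
Hermitian form $\langle X,Y\rangle_{\mathsf T}=\langle\mathsf TX,Y\rangle$. Since
$\mathsf T=\mathrm{Id}$ on $F$, we have $\langle Y,Y\rangle_{\mathsf T}=(1+o(1))\|Y\|^2$ on
$\Ran Q$. So this form is a scalar product on $\Ran Q$, for which $P$ is self-adjoint. The
eigenvalues $\lambda_1\le\dots\le\lambda_{n_0}$ are therefore real and semisimple, and there is
a basis of eigenvectors which is orthonormal in $\HS$ up to $o(1)$. Accretivity and
$P\sigma^{1/2}=0$ give $\lambda_1=0$.

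\emph{Step 3: the lower bound.} On the span of the first $k$ eigenvectors,
\[
\cE(Y)=\Re\langle Y,PY\rangle\le2\lambda_k\|Y\|^2 .
\]
Hence $\lambda_k\ge\mu_k/2$, and Proposition~\ref{prop:lower} gives
$\liminf h\log\lambda_k\ge-S_{(k)}$.

\emph{Step 4: the upper bound.} Let $X\in F_k$. Then $\mathsf TX=X$ and $\mathsf TDX=-DX$, so
$\langle X,DX\rangle=0$. Consequently,
\[
\langle QX,PQX\rangle_{\mathsf T}=\langle X,PQX\rangle=\cE(X)-\langle P^*X,(1-Q)X\rangle .
\]
The resolvent identity gives
\[
(1-Q)X=\frac1{2\pi i}\oint_{|z|=g/8}(P-z)^{-1}PX\,\frac{dz}z=O\big(g^{-1}\|PX\|\big).
\]
By \eqref{eq:Fk}, the Rayleigh quotient of $P$ for $\langle\cdot,\cdot\rangle_{\mathsf T}$ is
$O(e^{(3\epsilon-S_{(k)})/h})$ on the $k$-dimensional space $QF_k$. The min-max principle gives
the same bound for $\lambda_k$. For small $h$, the eigenvalue $\lambda_k$ does not depend on
$\epsilon$, so we may let $\epsilon\to0$. This proves \eqref{eq:main}. \qed

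\subsection{Proofs of Theorem~\ref{th:return} and Corollary~\ref{cor:davies}}

\begin{proof}[Proof of Theorem~\ref{th:return}]
The space $\Ran(1-Q)$ is invariant under $e^{-tP}$, and \eqref{eq:coercive} applies on it.
Hence $e^{-tP}(1-Q)=O(e^{-gt/2})$, where $g/2\ge\lambda_2$.

Since $P\sigma^{1/2}=P^*\sigma^{1/2}=0$, the Riesz projector of the simple eigenvalue $0$ is
$Q_1$. The almost orthonormal eigenbasis of Step~2 gives
$e^{-tP}(Q-Q_1)=O(e^{-\lambda_2t})$. This proves the upper bound. The lower bound is obtained
by testing on an eigenvector for $\lambda_2$.

Finally, $\tr\rho_0=1$ means that $Q_1Y_0=\hat\sigma^{1/2}$. The last claim then follows from
H\"older's inequality $\|\hat\sigma^{1/4}Y\hat\sigma^{1/4}\|_{\mathrm{tr}}\le\|Y\|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:davies}]
The sum $\bar\mu_1+\dots+\bar\mu_k$ is the infimum of $\tr(R\bar P_0)$ over the orthogonal
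projectors $R$ of rank $k$ in $\HS$. Since $\bar P_0$ is an average of unitary conjugates of
$P_0$, each such trace is at least $\mu_1+\dots+\mu_k$. Hence $\bar\mu_k\ge\mu_k/k$, and
Proposition~\ref{prop:lower} gives the first claim.

For $X\in F_k$, let $\bar X$ be its orthogonal projection onto $\ker D$. Since
$\Sigma_j\le\tau\max V$, the matrix $X-\bar X$ only involves energies below $\max V+1$. Under
the separation hypothesis, $\|X-\bar X\|\preceq\|DX\|$. Moreover,
\[
\langle\bar X,\bar P_0\bar X\rangle=\cE(\bar X)\le2\cE(X)+C\|X-\bar X\|^2 .
\]
Proposition~\ref{prop:upper} and the min-max principle give
$\bar\mu_k\preceq e^{-S_{(k)}/h}$. We conclude by letting $\theta\to0$.
\end{proof}

\appendix
\section{The spectral function in the forbidden region}

This appendix proves the lower bound on tunnelling used in \eqref{eq:pi}. It concerns only $H$,
and $V$ may be any smooth function. For ground states, bounds of this kind follow from
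positivity \cite{Si}. At excited energies, reverse Agmon estimates for individual
eigenfunctions are known in dimension one \cite{LL}, and in higher dimension under a control
assumption on the eigenfunctions near the caustic \cite{TW}. For the spectral function, no such
assumption is needed.

\begin{theorem}\label{th:agmon}
Let $E>\min V$ be a regular value of $V$. Then, uniformly in $y\in\T^d$,
\[
\lim_{h\to0}h\log\sum_{E_n\le E}u_n(y)^2=-2\phi_E(y).
\]
\end{theorem}

The proof compares two estimates on the Green function. At a real energy, positivity shows
that it attains the Agmon bound. At complex energies, it is strictly smaller because of damping
near the turning points. By Cauchy's formula, these two facts force some residue to be large.

\begin{proof}
The upper bound follows from (F1) and (F3). If the lower bound fails, there are $\gamma>0$, a
sequence $h\to0$ and points $y_h\to y$ such that
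\begin{equation}\label{eq:small}
|u_n(y_h)|\le e^{-(\phi_E(y)+2\gamma)/h}\qquad\text{whenever }E_n\le E .
\end{equation}
By (F2), this is impossible if $V(y)<E$. Hence $V(y)\ge E$. We write $\phi(e)=\phi_e(y)$.

\emph{Step 1: choice of an energy.} Choose $\rho>0$ such that $J=[E-4\rho,E]$ consists of
regular values above $\min V$, and $\phi(E)\le\phi\le\phi(E)+\gamma$ on $J$. Take
$M>\gamma/\rho^2$, and let $e$ minimize $\phi(e)+M(e-E+2\rho)^2$ on $J$. Then
$|e-E+2\rho|<\rho$. With $\ell=2M(e-E+2\rho)$, minimality gives
\begin{equation}\label{eq:parabola}
\phi(e+s)\ge\phi(e)-\ell s-Ms^2\qquad\text{for }|s|\le\rho .
\end{equation}

Let $0<r<R\le\rho/2$, to be chosen in Step~4. Let $\Omega=\{V<e+r\}$, whose closure does not
contain $y$. The function
\[
F(\zeta)=\one_\Omega(H-e-\zeta)^{-1}\delta_{y_h}\in L^2(\Omega)
\]
is meromorphic. Its poles are simple, and each $u_n$ contributes the residue
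$-u_n(y_h)\one_\Omega u_n$ at $\zeta=E_n-e$.

\emph{Step 2: a lower bound at a real point.} Let $\zeta_h=e^h-e=O(h)$, where $e^h$ is the
energy associated with $e$ in (F1). We claim that
\begin{equation}\label{eq:Flow}
\|F(\zeta_h)\|\ge\exp\big((o(1)-\phi(e))/h\big).
\end{equation}
Choose $W\in C_c^\infty(\Omega)$ such that $V+W\ge e+r/2$. Let
$\widetilde G=(H+W-e-\zeta_h)^{-1}$, which has norm $O(1/r)$. The resolvent identity gives
\[
\one_\Omega\widetilde G\delta_{y_h}=F(\zeta_h)-\one_\Omega\widetilde GWF(\zeta_h).
\]
It is therefore enough to bound from below
\[
\int_\Omega\widetilde G\delta_{y_h}\,dx
=\frac1h\int_0^\infty\Big(e^{-T(H+W-e-\zeta_h)/h}\one_\Omega\Big)(y_h)\,dT .
\]
By the Feynman--Kac formula, the integrand is non-negative.

Take a path from $y$ to $\{V\le e\}$ whose Agmon length at energy $e$ is at most
$\phi(e)+\epsilon$. Stop it at a point of $\Omega$ before it meets $\supp W$, and parametrize
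it with speed $2\sqrt{V-e}$. It then has a finite duration $T_0$, and
$\int(\frac14|\dot x|^2+V-e)\,dt$ is its Agmon length. As in \cite{Si}, Schilder's large
deviation lower bound shows that the integrand is at least $\exp(-(\phi(e)+2\epsilon)/h)$ for
$T$ near $T_0$ and $h$ small. This proves \eqref{eq:Flow}.

\emph{Step 3: upper bounds on a contour.} Consider the boundary of the rectangle
$\{s+it:-r\le s\le R,\ |t|\le R\}$. Move its vertical sides by $O(h)$, so that it stays at
distance at least $h^{d+1}$ from all the $E_n-e$. We claim that, on this contour,
\begin{equation}\label{eq:Fup}
h\log\|F(s+it)\|\le-\phi(e+s)+Cr^{3/2}-c|t|^{3/2}\one_{\{|t|\ge r\}}+o(1),
\end{equation}
where $c,C>0$ depend only on $V$ and $J$.

Let $\lambda=e+s+it$. By symmetry of the Green kernel, $\|F(s+it)\|$ is the supremum of
$|((H-\lambda)^{-1}g)(y_h)|$ over the unit vectors $g\in L^2(\Omega)$. By interior regularity
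near $y$, it suffices to bound $(H-\lambda)^{-1}g$ in weighted $L^2$ norms. Following the
gradient of $V$ shows that $\phi_{e+s}\le Cr^{3/2}$ on $\Omega$. Hence (F3) gives
\eqref{eq:Fup} for $|t|<r$.

For $|t|\ge r$, let $\varrho=\Re\sqrt{V-\lambda}>0$, and let $\varphi$ be a smooth real
function with $|\nabla\varphi|<\varrho$. The operator $e^{\varphi/h}(H-\lambda)e^{-\varphi/h}$
has principal symbol $(\xi+i\nabla\varphi)^2+V-\lambda$. If this symbol vanished, we would have
$2\xi\cdot\nabla\varphi=t$, and therefore
\[
|\nabla\varphi|^2-\frac{t^2}{4|\nabla\varphi|^2}\ge|\nabla\varphi|^2-|\xi|^2
=V-\Re\lambda=\varrho^2-\frac{t^2}{4\varrho^2}.
\]
This contradicts $|\nabla\varphi|<\varrho$. The operator is thus semiclassically elliptic, and
its inverse is $O(1)$, locally uniformly in $\lambda$.

Let $d^\lambda$ be the distance for the length element $\varrho\,|dx|$. By scaling and
mollification, we can choose $\varphi$ uniformly close to $d^\lambda(\cdot,\Omega)$. This
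gives $h\log\|F(s+it)\|\le-d^\lambda(y,\Omega)+o(1)$.

It remains to estimate $d^\lambda$. We have $\varrho\ge\sqrt{(V-e-s)_+}$ everywhere. By
homogeneity, the difference is at least $c_0|t|^{1/2}$ where $0\le V-e-s\le4|t|$. Since
$V(y)\ge e+2R$, every path from $y$ to $\Omega$ crosses the layer
$\{0\le V-e-\max(s,r)\le|t|\}$. This layer is contained in the previous region, and crossing it
requires a Euclidean length at least $|t|/\|\nabla V\|_\infty$. Hence
\[
d^\lambda(y,\Omega)\ge d_{e+s}(y,\Omega)+c|t|^{3/2}\ge\phi(e+s)-Cr^{3/2}+c|t|^{3/2},
\]
which proves \eqref{eq:Fup}.

\emph{Step 4: Cauchy's formula.} Fix $R$ so small that $4M\sqrt R\le c$ and
$(|\ell|+MR)R\le\gamma/2$. Set $\beta=MR/2$ and
\[
m(\zeta)=\exp\Big(-\frac{(\ell-\beta)\zeta+2M\zeta^2}h\Big).
\]
By \eqref{eq:parabola} and \eqref{eq:Fup}, on the contour we have
\[
h\log\|mF\|+\phi(e)\le\beta s-Ms^2+2Mt^2-c|t|^{3/2}\one_{\{|t|\ge r\}}+Cr^{3/2}+o(1).
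\]
Note that $c|t|^{3/2}\ge4Mt^2$ for $|t|\le R$. Up to $O(r^{3/2})+o(1)$, the right-hand side is
therefore at most $-\beta r$ on the left side, $-MR^2/2$ on the right side, and $-3MR^2/2$ on
the horizontal sides. We fix $r$ so small that it is bounded by a negative constant on the
whole contour.

Now apply the residue theorem to $m(\zeta)F(\zeta)/(\zeta-\zeta_h)$. The contour integral is
exponentially smaller than $e^{-\phi(e)/h}$. At the $O(h^{-d})$ poles $E_n-e$ inside the
contour, we have $E_n\le E$, $|m|\le Ce^{\gamma/2h}$ and $|E_n-e-\zeta_h|\ge h^{d+1}$. By
\eqref{eq:small} and $\phi(e)\le\phi(E)+\gamma$, the sum of their residues is also
exponentially smaller than $e^{-\phi(e)/h}$. The same must then hold for the remaining residue
$m(\zeta_h)F(\zeta_h)$. Since $|m(\zeta_h)|$ is bounded from below, this contradicts
\eqref{eq:Flow}.
\end{proof}

\end{document}
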